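\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\fix}{fix}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\arcsinh}{arcsinh}

\title{On the diameter of finite covers to second order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the diameter of a uniformly random cover of a closed hyperbolic surface up to an additive $o(1)$. It follows that every closed hyperbolic surface has, in every large degree, a cover of diameter at most $\log g+\log\log g+\log 8+o(1)$, where $g$ is the genus of the cover.
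\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a closed orientable hyperbolic surface of genus $g$. Comparing the area of $X$ with that of a ball shows that $\diam(X)\geq\log g$, and the best known lower bound \cite{Bav} adds only a constant. Budzinski--Curien--Petri \cite{BCP} constructed surfaces of diameter $(1+o(1))\log g$, and Mathien--Petri \cite{MaP} lowered this to $\log g+25\log\log g+O(1)$. Cai--Luo \cite{CL} proved that $(1+o(1))\log g$ is attained along some sequence of finite covers of any given surface. We sharpen all three upper bounds by computing the diameter of a typical cover.

\begin{definition}
Let $S=\Gamma\backslash\HH$ be a closed orientable hyperbolic surface. The \emph{uniformly random cover} $X_n$ is the degree $n$ cover of $S$ whose monodromy is a uniformly random element of $\Hom(\Gamma,S_n)$.
\end{definition}

\begin{theorem}\label{main}
Fix $S$, and put $g=n(g(S)-1)+1$. For every $\epsilon>0$, with probability tending to $1$ as $n\to\infty$, the diameter of $X_n$ is within $\epsilon$ of
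\[
\log g+\log\log g+\log\max\left\{8,\ \frac{2\pi}{\arctan\sinh\big(\sys(X_n)/2\big)}\right\}.
\]
\end{theorem}

The maximum is bounded in terms of $S$, and it equals $8$ exactly when $\sys(X_n)\geq2\arcsinh1$. This leads to a bound whose constant does not depend on $S$.

\begin{theorem}\label{exist}
For every $S$ and every large $n$, there is a connected degree $n$ cover $X$ of $S$ whose genus $g$ satisfies
\[
\diam(X)\leq\log g+\log\log g+\log8+o(1).
\]
In particular, the minimal diameter of a closed hyperbolic surface of genus $g$ obeys the same bound as $g\to\infty$.
\end{theorem}

We do not decide whether specially chosen covers can have diameter $\log g+O(1)$. Theorem \ref{main} shows only that such covers form a vanishing proportion of all covers. Nor do we claim that the constant $\log8$ in Theorem \ref{exist} is optimal.

\subsection{Related work}
Theorem \ref{main} is a surface version of the theorem of Bollob\'as and Fernandez de la Vega \cite{BF} on random regular graphs. For $X_n$, the spectral gap theorems of \cite{MNP,MPvH} give diameter $O(\log g)$; we know of no earlier determination of the leading constant. The papers \cite{BCP,MaP,CL} glue pairs of pants independently and explore the result. The surface relation rules out such independence for $X_n$, and we instead adapt the switching method for random graphs \cite{McK}. Tangle-freeness was brought to hyperbolic surfaces in \cite{MT}. Our proof of it combines the expansion of Magee--Puder--van Handel \cite{MPvH} with Markov's inequality, as in \cite{CGTV}, and with a trace argument in the style of \cite{BS}. Related estimates on common fixed points appear in \cite{KT}.

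\section{Finite covers with small diameter}\label{sec:main}

This section deduces Theorems \ref{main} and \ref{exist} from the Two-Point Theorem, whose proof is completed in Section \ref{sec:dist}. The argument rests on two ideas:
\begin{enumerate}
\item one can create or destroy a prescribed geodesic between two points by cutting the cover along two closed lifts of a long geodesic of $S$ and regluing crosswise;
\item counting these operations in two ways shows that the probability of seeing no short geodesic between two points is that of a Poisson law.
\end{enumerate}

\subsection{Tame covers}
Let $\Delta=\diam(S)$. Fix $o\in\HH$ on no axis of $\Gamma$, and put $|\gamma|=d(o,\gamma o)$. Given $\phi\in\Hom(\Gamma,S_n)$, we write $\gamma i$ for $\phi(\gamma)(i)$. The cover is $X=\Gamma\backslash(\HH\times[n])$, and $[z,i]$ is the image of $(z,i)$. We call $\HH\times\{i\}$ a \emph{sheet} and $[o,i]$ a \emph{vertex}.

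\emph{Arcs} are geodesic. The arcs from $x=[p,i]$ to $y=[q,j]$ are the images of the segments $[p,\gamma q]\times\{i\}$ with $\gamma j=i$. When $\gamma j=i$ we say that $\gamma$ \emph{joins} $x$ to $y$. In any case, $d(p,\gamma q)$ is called the length of $\gamma$. A \emph{loop} is a nonconstant arc from a point to itself, and a point is \emph{$m$-thick} if it has no loop of length at most $m$.

Constants $C,c>0$ depend only on $S$, and $n$ is always large. We set
\[
L=\log n,\qquad r_k=(\log L)^{k+1}\quad(1\leq k\leq6),
\]
and round to integers where needed. A quantity is \emph{negligible} if it is $O(L^{-K})$ for every $K$, and is written $n^{-\infty}$ if it is $O(n^{-K})$ for every $K$. A ball of radius $m$ in $X$ contains at most $Ce^m$ vertices. A loop of length $m$ is based within $m/2+C$ of the closed geodesic homotopic to it.

\begin{definition}
$X$ is \emph{$m$-tangle-free} if, in each sheet, distinct lifts of closed geodesics of length at most $m$ are more than $m$ apart. It is \emph{$m$-tame} if it also has at most $e^{2r_2}$ closed geodesics of length at most $r_2$. \emph{Tame} means $r_6$-tame.
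\end{definition}

Suppose $X$ is $m$-tangle-free with $m\geq C$. Then the loops of length at most $m/2$ at any point generate a cyclic group. Consequently,
\begin{equation}\label{cyclic}
\text{two points are joined by at most $Cm'$ arcs of length $\leq m'$}
\end{equation}
whenever $1\leq m'\leq m/4$. The following is proved in Section \ref{sec:mix}.

\begin{proposition}\label{tame}
$X_n$ is tame with probability tending to $1$, and $\EE\fix\phi(\gamma)=O(1)$ for each fixed $\gamma\neq1$.
\end{proposition}

\subsection{The Two-Point Theorem}
Consider one or two pairs $(x,y)=([p,i],[q,j])$, with $p,q\in B(o,\Delta)$. Call their points \emph{marked}. \emph{Local data} specify, for any two marked points (equal or not), which elements of length at most $r_5$ join them. Let $\G$ be the event that $X_n$ is tame and has given local data. Only $e^{O(r_5)}$ choices of local data make $\G$ nonempty.

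On $\G$, the loops of length at most $r_5$ at a marked point $x$ generate a known cyclic group $\Lambda_x$, possibly trivial. Whether $\gamma$ joins $x$ to $y$ depends only on $\Lambda_x\gamma\Lambda_y$. Let $L\leq R\leq L+2\log L$. Choose a shortest element of each double coset, let $\A(x,y)$ consist of the chosen elements of length at most $R$, and put
\[
\lambda(x,y)=\#\A(x,y)/n=O(L^2).
\]

\begin{theorem}[Two-Point Theorem]\label{two}
The following estimates hold uniformly in the marked points, the local data and $R$.
\begin{enumerate}[label=(\roman*)]
\item Let $\lambda$ be the sum of $\lambda(x,y)$ over the pairs. If there are two pairs, assume that on $\G$ each of them has a point at distance more than $r_5$ from both points of the other. Then
\[
\PP\big(\G,\ d(x,y)>R\text{ for each pair}\big)\leq(1+o(1))e^{-\lambda}\PP(\G)+O(n^{-10}).
\]
\item For a single pair,
\begin{multline*}
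\PP\big(\G,\ d(x,y)>R\big)\\ \geq(1-o(1))e^{-\lambda(x,y)}\PP\big(\G,\ d(x,y)>L-r_1\big)-O(n^{-10}).
\end{multline*}
\end{enumerate}
\end{theorem}

To evaluate $\lambda$, put $\kappa(t)=\frac2\pi\arctan\sinh(t/2)$. Let $\kappa_x=\kappa(d(p,\delta p))$ if $\Lambda_x=\langle\delta\rangle\neq1$, and $\kappa_x=1$ otherwise.

\begin{lemma}\label{count}
For fixed $p,q$, uniformly in the local data,
\[
\lambda(x,y)=(\kappa_x\kappa_y+o(1))\frac{e^R}{4(g-1)}.
\]
\end{lemma}

\begin{proof}
The Dirichlet domain $D_x$ of $\langle\delta\rangle$ at $p$ is a strip, bounded by two geodesics at distance $d(p,\delta p)/2$ from $p$. By the formula for the angle of parallelism, the rays from $p$ that stay in $D_x$ fill two intervals of directions, of total proportion $\kappa_x$. Define $D_y$ in the same way at $q$. A trivial group has the whole plane as its domain.

Let $\gamma$ have length at least $L/2$. Let $\theta$ be the direction of $\gamma q$ at $p$, and $\theta'$ that of $\gamma^{-1}p$ at $q$. If $\gamma$ is shortest in its double coset, then $\gamma q\in D_x$ and $\gamma^{-1}p\in D_y$. So $\theta,\theta'$ lie within $o(1)$ of the respective intervals.

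Conversely, suppose they lie in these intervals, at least $1/L$ from the endpoints. Then $p\in\gamma D_y$, so the whole orbit $\gamma\Lambda_yq$ is at distance at least $L/2$ from $p$. This orbit lies within $r_5$ of a geodesic, so it subtends an angle $e^{-L/2+O(r_5)}$ at $p$. Hence it lies in the interior of $D_x$. Likewise $\Lambda_xp$ lies in the interior of $\gamma D_y$. Thus $\gamma$ is the unique shortest element of its double coset.

Finally, the number of elements of length at most $R$ is asymptotic to $\pi e^R/\operatorname{area}(S)$, and their pairs $(\theta,\theta')$ equidistribute on the torus \cite{Good,Mar}. Equidistribution is automatically uniform over products of intervals.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Put $R(t)=\log(4(g-1)tL)$. For $R=R(t)$, Lemma \ref{count} gives
\[
e^{-\lambda(x,y)}=n^{-\kappa_x\kappa_yt+o(1)}.
\]
Let $\ell_0=2\arcsinh1$, so that $\kappa(\ell_0)=1/2$, and let $M(\ell)=\max\{2,1/\kappa(\ell)\}$. We must show that $\diam(X_n)=R(M(\sys X_n))+o(1)$. The variable $\min\{\sys X_n,\ell_0\}$ takes values in a fixed finite set, so we may treat each value $\ell$ separately. Fix a small $\epsilon>0$.

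\emph{Upper bound.} Take $t=M(\ell)+\epsilon$, and choose a constant $A$ with $\kappa(A)^2t>2$ and $\kappa(A)\kappa(\ell)t>1$. Let $p,q$ range over a finite $\epsilon$-net of $B(o,\Delta)$. In a tame cover, only $n^{o(1)}$ points over the net fail to be $A$-thick. Sum Theorem \ref{two}(i) over $i,j$ and over the local data compatible with $\sys X_n\geq\ell$. On the event that $X_n$ is tame and $\sys X_n\geq\ell$, the expected number of pairs at distance more than $R(t)$ is then at most
\[
n^{2-\kappa(A)^2t+o(1)}+n^{1-\kappa(A)\kappa(\ell)t+o(1)}+n^{-\kappa(\ell)^2t+o(1)}+O(n^{-7})=o(1).
\]
So with high probability, $\sys X_n\geq\ell$ implies $\diam(X_n)\leq R(t)+2\epsilon$.

\emph{Lower bound from generic pairs.} In a tame cover, the $r_6/2$-neighborhoods of the primitive closed geodesics of length at most $r_5$ are disjoint annuli. Hence all but $o(n)$ vertices are $r_5$-thick. Moreover, only $o(n)$ vertices lie within $L-r_1$ of a given point.

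Take $R=R(2-\epsilon)$. Let $Z$ count the ordered pairs of $r_5$-thick vertices at distance more than $R$, with $Z=0$ if $X_n$ is not tame. All these pairs have the same $\lambda$. Theorem \ref{two} gives $\EE Z\sim\mu$, where $\mu=n^2e^{-\lambda}=n^{\epsilon+o(1)}$. In $\EE Z^2$, the terms that violate the assumption of (i) contribute at most $e^{Cr_5}\EE Z$, and the others at most $(1+o(1))\mu^2$. Hence $Z>0$ with high probability.

\emph{Lower bound from the systole.} Suppose $\ell<\ell_0$, and take $R=R(1/\kappa(\ell)-\epsilon)$. Choose representatives $\delta$ of the finitely many conjugacy classes of translation length $\ell$, each with a point $p\in B(o,\Delta)$ on its axis. If $X_n$ is tame with systole $\ell$, then for some $\delta$ and $i$ the event
\[
\E_i=\{X_n\text{ is tame and }\Lambda_{[p,i]}=\langle\delta\rangle\}
\]
occurs. Let $Z_i$ count the $r_5$-thick vertices at distance more than $R$ from $[p,i]$, and put $\mu=ne^{-\lambda}=n^{\kappa(\ell)\epsilon+o(1)}$. As before,
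\begin{align*}
\EE[Z_i;\E_i]&=(1+o(1))\mu\,\PP(\E_i)+O(n^{-7}),\\
\EE[Z_i^2;\E_i]&\leq(1+o(1))\mu^2\PP(\E_i)+O(n^{-7}).
\end{align*}
Chebyshev's inequality gives $\PP(\E_i,Z_i=0)\leq o(1)\PP(\E_i)+O(n^{-7})$. Since $\sum_i\PP(\E_i)\leq\EE\fix\phi(\delta)=O(1)$, summing over $i$ finishes the proof. \qed

\subsection{Proof of Theorem \ref{exist}}
A primitive closed geodesic of $X_n$ shorter than $\ell_0$ comes from a $d$-cycle of $\phi(\gamma)$, where $\gamma$ represents a primitive closed geodesic of $S$ shorter than $\ell_0/d$. There are finitely many such geodesics and values of $d$. By Maoz \cite{Maoz}, the corresponding cycle counts converge jointly to independent Poisson variables. So $\PP(\sys X_n\geq\ell_0)$ is bounded away from zero for large $n$, and Theorem \ref{main} applies. For the last assertion, take $S$ of genus two and $n=g-1$. \qed

\section{Tangles and mixing in random covers}\label{sec:mix}

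\subsection{Proof of Proposition \ref{tame}}
By \cite[Theorem 1.7]{MPvH}, if $\gamma$ has word length at most $\nu$ and $n\geq C\nu^C$, then
\[
\Big|\EE\fix\phi(\gamma)-\sum_{k=-1}^{\nu-1}a_k(\gamma)n^{-k}\Big|\leq(C\nu)^{C\nu}n^{-\nu},
\]
where the $a_k(\gamma)$ do not depend on $n$ or $\nu$. For $\gamma\neq1$ we have $a_{-1}(\gamma)=0$, and $a_0(\gamma)$ is the number of divisors of the largest $k$ for which $\gamma$ is a $k$-th power \cite[Theorem 1.2]{MP}.

Let $f(t)=\sum_{k<\nu}a_k(\gamma)t^{k+1}$. There is an integer $N$ with $4\nu^2\leq N\leq(C\nu)^C$ such that the error above is at most $N/n$, and $|f(1/n)|\leq2$, for all $n\geq N$. These points $1/n$ are $N^{-2}$-dense in $[0,1/N]$. On that interval Markov's polynomial inequality gives $\|f'\|_\infty\leq2\nu^2N\|f\|_\infty$. Hence $\|f\|_\infty\leq4$ and $\|f''\|_\infty\leq16\nu^4N^2$. Taylor's formula yields
\begin{equation}\label{fix}
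\EE\fix\phi(\gamma)=a_0(\gamma)+O(L^C/n)\qquad(\gamma\neq1,\ |\gamma|\leq L^2).
\end{equation}
In particular, the expected number of closed geodesics of length at most $r_2$ is $O(r_2e^{r_2})$. So there are at most $e^{2r_2}$ of them with high probability.

If $X_n$ is not $r_6$-tangle-free, then two noncommuting elements $\gamma_1,\gamma_2$ with $|\gamma_1|,|\gamma_2|\leq Cr_6$ fix a common label. There are $n^{o(1)}$ such pairs of elements; fix one. Every subgroup of $\Gamma$ with at most three generators is free. Let $v_1,\dots,v_J$ be the positive words in $\gamma_1,\gamma_2$ of length $\lceil2\log_2n\rceil$, so that $J\geq n^2$. No two of them commute. In a free group, $u^2v^{-2}$ is neither trivial nor a proper power unless $u$ and $v$ commute \cite{LyS}. Applying this in the subgroup generated by $v_k$, $v_l$ and a putative root, we get $a_0(v_k^2v_l^{-2})=1$ for $k\neq l$.

Let $Q$ be the average of the permutation matrices $\phi(v_k^2)$. By \eqref{fix},
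\[
\EE\operatorname{tr}(QQ^*)\leq n/J+1+O(L^C/n).
\]
The matrix $Q$ fixes the constant vector, so $\operatorname{tr}(QQ^*)\geq1$. If $\gamma_1,\gamma_2$ fix a common label, then $Q$ fixes a second independent vector and $\operatorname{tr}(QQ^*)\geq2$. That event therefore has probability $O(L^C/n)$, and a union bound completes the proof. \qed

\subsection{Mixing on pairs}
Let $a,b$ be the first two standard generators of $\Gamma$. On functions of ordered pairs of distinct labels, define
\[
P\Phi(i,j)=\frac13\sum_{\xi\in\{a,a^2,b\}}\Phi(\xi^{-1}i,\xi^{-1}j).
\]
We say $X$ is \emph{mixing} if $P$ has norm at most $\rho$ on functions of mean zero. Here $\rho<1$ is the constant supplied by the next proposition.

\begin{proposition}\label{mixing}
There is $\rho<1$ such that the probability that $X_n$ is $r_2$-tangle-free but not mixing is $n^{-\infty}$.
\end{proposition}

\begin{proof}
Write $(\sigma,\tau)=(\phi(a),\phi(b))$, and let $\PP_0$ be the uniform measure on $S_n^2$.

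\emph{Step 1: comparison with $\PP_0$.} Put $f_h=\sum_\chi\chi(1)^{1-2h}\chi$, summing over the irreducible characters of $S_n$. By Frobenius' formula, the density of $(\sigma,\tau)$ with respect to $\PP_0$ is at most $f_{g(S)-1}([\sigma,\tau])$. Under $\PP_0$, the commutator has density $f_1$. Also $\sum_\chi\chi(1)^{-1}=O(1)$ by \cite[Theorem 1.1]{LiS}.

Split $f_{g(S)-1}$ according to whether $\chi(1)\leq M$. The first part is bounded by $CM$, and the second has $L^2$ norm at most $CM^{-1/2}$. Since $\|f_1\|_2\leq C$, any event $E$ about $(\sigma,\tau)$ satisfies $\PP(E)\leq CM\PP_0(E)+CM^{-1/2}$. Hence $\PP(E)\leq C\PP_0(E)^{1/3}$.

\emph{Step 2: two likely events.} For a function $f$ on labels or on pairs, put $\mathcal Q(f)=\|f-f\circ\sigma\|^2+\|f-f\circ\tau\|^2$. With $\PP_0$-probability tending to $1$, we have $\|\Phi\|^2\leq C\mathcal Q(\Phi)$ for all mean zero $\Phi$ on pairs \cite{FJRST,BC}. By Maurey's concentration inequality \cite{Mau}, the set of points within Hamming distance $t$ of a set of measure at least $1/2$ has measure at least $1-Ce^{-ct^2/n}$. Thus, except with probability $n^{-\infty}$, the pair $(\sigma,\tau)$ agrees with such an expanding pair $(\sigma_0,\tau_0)$ outside a set $I$ of at most $n^{0.6}$ labels.

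Next consider the graph with edges $(i,\sigma i)$ and $(i,\tau i)$. The $\PP_0$-probability that some $s$ vertices span more than $3s/2$ edges is at most $\binom ns4^s(s/n)^{3s/2}$. The sum of these bounds over $r_1\leq s\leq n^{0.7}$ is $n^{-\infty}$. By Step 1, we may assume both events for $X_n$ as well.

\emph{Step 3: the spectral gap.} If $X$ is $r_2$-tangle-free, then $s<r_1$ vertices span at most $s$ edges, because $\langle a,b\rangle$ is free. So every set of $s\leq n^{0.7}$ vertices is left by at least $s/2$ edges. Cheeger's inequality gives $\|f\|^2\leq C\mathcal Q(f)$ for $f\geq0$ supported on such a set.

For arbitrary $f\geq0$, apply this to $(f-\theta)_+$, where $\theta$ is the $n^{0.7}$-th largest value of $f$. With $I'=I\cup\sigma_0I\cup\tau_0I$, we obtain
\[
\|f1_{I'}\|^2\leq C\mathcal Q(f)+Cn^{-0.1}\|f\|^2.
\]
Take $f(i)=\|\Phi(i,\cdot)\|$ and $f(i)=\|\Phi(\cdot,i)\|$; both satisfy $\mathcal Q(f)\leq\mathcal Q(\Phi)$. The form associated with $(\sigma_0,\tau_0)$ exceeds $\mathcal Q(\Phi)$ by at most $C$ times the sum of $|\Phi|^2$ over the pairs meeting $I'$. Hence, for $\Phi$ of mean zero,
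\[
\|\Phi\|^2\leq C\mathcal Q(\Phi)+Cn^{-0.1}\|\Phi\|^2.
\]
Finally, $\|\Phi\|^2-\|P^*\Phi\|^2$ is one ninth of the sum of the squared distances between $\Phi\circ\sigma$, $\Phi\circ\sigma^2$ and $\Phi\circ\tau$. This is at least $c\mathcal Q(\Phi)$.
\end{proof}

\section{Switching along closed geodesics}\label{sec:switch}

\subsection{Random curves}
Let $T=L^2$, and let $\xi_1,\dots,\xi_T$ be independent and uniform in $\{a,a^2,b\}$. The group $F=\langle a,b\rangle$ is free and convex cocompact, and its limit set $\partial F$ is not the whole circle.

Let $z$ be a point on a geodesic $\alpha\subset\HH$. There are $h,h'\in\Gamma$ such that $h\partial F$ and $h'\partial F$ are seen from $z$ within angle $1/10$ of the two normals to $\alpha$. By compactness of $T^1S$, we may fix such a choice with $ho$ and $h'o$ within $C$ of $z$. Put
\[
w=h\xi_1\cdots\xi_Th'^{-1},\qquad z_k=h\xi_1\cdots\xi_ko.
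\]
Positive words do not cancel, so the $z_k$ form a uniform quasi-geodesic from near $z$ to near $wz$. The points $wz$ and $w^{-1}z$ are far from $z$, in directions close to the two normals. Therefore the axis $A_w$ of $w$ crosses $\alpha$ at a point $z'$ within a constant $D$ of $z$. The $z_k$ stay within $C$ of $A_w$ and run once around the circle $A_w/\langle w\rangle$, whose length is at least $cL^2$.

Suppose $w$ fixes two labels $i_1\neq i_2$. Then $A_w\times\{i_e\}$ projects to a closed geodesic $\CC_e$ of $X$, parametrized by this circle. We call $u_e=[z,i_e]$ its \emph{base point}.

The labels of the vertices $[z_k,i_1]$ and $[z_k,i_2]$ form a Markov chain with transition operator $P$. The element $w$ fixes $i_1$ and $i_2$ exactly when this chain ends at $h'^{-1}(i_1,i_2)$. If $X$ is mixing, then $\rho^{T/4}=n^{-\infty}$, so
\begin{equation}\label{close}
\PP_\xi(w\text{ fixes }i_1\text{ and }i_2)=(1+O(1/n))\,n^{-2}.
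\end{equation}
The \emph{random curves} are obtained by conditioning on this event.

By the same estimate, the conditioned letters outside any window of $T/4$ consecutive times have density at most $2$ with respect to independent letters. So, at the cost of a factor $2$, an event that ignores such a window can be estimated using two independent chains, one run forward from time $0$ and one backward from time $T$. We read times modulo $T$, and write $|k|$ for the distance to $0$. In $m$ steps, either coordinate of either chain lands in a given union of $N$ unit balls with probability at most
\begin{equation}\label{spread}
CN(\rho^m+1/n).
\end{equation}

\begin{definition}
A \emph{chord} is an arc, possibly constant, between two parameter points of $\CC_1\sqcup\CC_2$ that is not homotopic to a path between them along one of the curves. We say $X$ has \emph{few arcs up to $m_0$} if, for $r_1\leq m\leq m_0$, any two points are joined by at most $e^{m/\log L}$ arcs of length at most $m$.
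\end{definition}

The curves are simple and disjoint when there is no constant chord. By \eqref{cyclic}, an $m$-tangle-free cover has few arcs up to $m/4$.

\begin{lemma}[Chord Lemma]\label{chord}
There is a constant $K\geq1$ with the following property. Let $r_1\leq r\leq\sqrt L$, and let $X$ be mixing, with few arcs up to $Kr$.
\begin{enumerate}[label=(\alph*)]
\item All but a negligible proportion of the points in any fiber of $X\to S$ are $r$-thick.
\item Suppose $u_2$ is $Kr$-thick and $d(u_1,u_2)>Kr$. Except with negligible probability, no chord of length at most $r$ has an end on $\CC_2$. If $u_1$ is also $Kr$-thick, the same holds for $\CC_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a pair of labels \emph{$r'$-bad} if some $\gamma'\neq1$ with $|\gamma'|\leq r'$ maps one of its entries to one of its entries. Let $r\leq r'\leq Cr$ and $m=K_1r'$, where $K_1$ is a large constant.

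Start the chain anywhere, and let $v$ be the product of the next $m$ letters. If the new state is $r'$-bad, then $\gamma=v\gamma'v^{-1}$ maps an entry of the old state to an entry of the old state, and $|\gamma|\leq Cm$. There are at most $Ce^{r'}$ choices of $\gamma'$ and $4e^{Cm/\log L}$ choices of $\gamma$. Given both, $v$ lies in a coset of a cyclic centralizer, which leaves at most $Cm$ possibilities. Each has probability at most $(2/3)^m$, since at every step at most two of the three letters are compatible with a given positive word. So the new state is $r'$-bad with probability at most $e^{-r'}$. The same holds for the backward chain. Taking $r'=r+2\Delta$ and starting from the uniform distribution proves (a).

For (b), consider a chord of length at most $r$ whose ends are near times $k$ and $k'$. Suppose first that $|k-k'|\geq K_1r$. One of the three gaps between $0,k,k'$ has length at least $T/3$, and we use it as the window. Conditionally on one of the two ends, the other is then reached by at least $K_1r/2$ further independent steps. By \eqref{spread}, such a chord exists with probability at most $e^{-r}$ for given $k,k'$.

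If instead $|k-k'|<K_1r$, then the states at times $k$ and $k'$ are $r'$-bad, with $r'=CK_1r$. So, except with probability $CT^2e^{-r}$, every chord of length at most $r$ has $|k|,|k'|\leq K_1r'$. If $K$ is large, such a chord yields an arc from $u_1$ to $u_2$, or a loop at the base point of its curve, of length at most $Kr$.
\end{proof}

\subsection{The Switching Lemma}
Suppose $\CC_1$ and $\CC_2$ are simple and disjoint. Cut $X$ along them, and glue the left side of each to the right side of the other, matching parameters. The result is a cover $X'$ of $S$ with the same labeled fiber over $o$. We call this a \emph{switch}. Switching $X'$ along the two new curves gives back $X$. A point $[p,i]$ with $p\in B(o,\Delta)$ keeps its name if it is more than $\Delta$ from the curves.

An arc of $X'$ that crosses the curves is cut into \emph{pieces}, which are arcs of $X$. At each crossing, one adjacent piece ends on $\CC_1$ and the other on $\CC_2$. Pieces between two crossings are chords.

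\begin{lemma}\label{nonew}
Let $r_2\leq m\leq r_6$, and suppose no chord of length at most $3m$ has an end on $\CC_2$. Then every closed geodesic of $X'$ of length at most $m$ misses the curves. If $X$ is $m$-tame, so is $X'$.
\end{lemma}

\begin{proof}
A closed geodesic that crosses the curves contains a chord ending on $\CC_2$. This proves the first assertion.

Now take an arc of $X'$ of length at most $m$ between two closed geodesics of length at most $m$, and suppose it crosses the curves. Its piece ending on $\CC_2$ cannot be a chord, so it joins $\CC_2$ to one of these closed geodesics. Going along this piece, around the geodesic and back gives a chord of length at most $3m$, a contradiction. So all such arcs are already present in $X$.
\end{proof}

Fix $x=[p,i]$, $y=[q,j]$ and $\gamma\in\Gamma$. Let $\alpha=[p,\gamma q]$, parametrized by length, and fix $z\in\alpha$ more than $D$ from both ends. Put $i_1=i$.

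A \emph{choice} in $X$ is a word $\xi_1\cdots\xi_T$ together with a label $i_2\neq i_1$, such that $w$ fixes $i_1$ and $i_2$. If $\gamma$ joins $x$ to $y$, then $i_2$ is arbitrary. Otherwise we require $i_2=\gamma j$. The \emph{weight} of a choice is the probability of its word, and a \emph{random choice} is drawn proportionally to weight.

Let $\alpha^-$ and $\alpha^+$ be the images of $[p,z']\times\{i\}$ and $[z',\gamma q]\times\{\gamma j\}$. Thus $\alpha^-$ runs from $x$ to $\CC_1$. The arc $\alpha^+$ ends at $y$; it starts on $\CC_1$ if $\gamma$ joins $x$ to $y$, and on $\CC_2$ otherwise. A choice is \emph{clean} if the curves are simple and disjoint, are more than $\Delta$ from $x$ and $y$, and meet $\alpha^\pm$ only in the endpoints over $z'$.

\begin{lemma}[Switching Lemma]\label{switch}
Let $\U$ and $\V$ be sets of $r_2$-tangle-free covers. Suppose $\gamma$ joins $x$ to $y$ in every member of $\U$ and in no member of $\V$. Let $0\leq\eta\leq1/2$.
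\begin{enumerate}[label=(\alph*)]
\item Suppose that in each mixing $X\in\U$, with probability at least $1-\eta$, a random choice is clean and gives $X'\in\V$. Then
\[
\PP(\U)\leq(1+O(\eta+1/n))\,\PP(\V)/n+n^{-\infty}.
\]
\item Suppose that in each mixing $X\in\V$, with probability at least $1-\eta$, a random choice is clean and gives $X'\in\U$. Then
\[
\PP(\U)\geq(1-O(\eta+1/n))\,\PP(\V)/n-n^{-\infty}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The arcs $\alpha^-$ and $\alpha^+$ lie on opposite sides of the axis. So switching along a clean choice reverses whether $\gamma$ joins $x$ to $y$. The new curves form a clean choice in $X'$ with the same word. This defines a weight-preserving involution on covers with a clean choice, and all covers are equally likely.

By \eqref{close}, the total weight of all choices is $(1+O(1/n))n^{-1}$ in a mixing member of $\U$, and $(1+O(1/n))n^{-2}$ in a mixing member of $\V$. It is at most $n$ in any cover. Now count in two ways the clean choices leading from one set to the other, and discard the non-mixing covers by Proposition \ref{mixing}.
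\end{proof}

\subsection{Removing an arc}
When $\gamma$ joins $x$ to $y$, we also write $\alpha$ for the resulting arc of $X$. Let $z=\alpha(t)$, so that $u_1$ lies on this arc. For a fixed constant $C_0$, which is specified in the proof of Proposition \ref{sparse}, we consider the condition
\begin{equation}\label{escape}
d(u_1,\alpha(t'))\geq\min\{|t'-t|-C_0,\ r_3\}\qquad\text{for all }t'.
\end{equation}

\begin{lemma}\label{remove}
Let $r_3\leq m\leq r_6$, and let $X$ be mixing and $m$-tame, with few arcs up to $3K^2m$. Suppose $\gamma$ joins $x$ to $y$ and has length at most $2L$, and that $u_1$ is $r_2$-thick and satisfies \eqref{escape}. Let $Y\subset X$ contain the $\Delta$-balls about $x$ and $y$, be covered by $e^{4r_2}$ unit balls, and satisfy $d(u_1,Y)\geq r_3/2$. Except with negligible probability, a random choice has the following properties.
\begin{enumerate}[label=(\alph*)]
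\item It is clean, and the curves miss $Y$.
\item $d(\CC_2,Y\cup\alpha)>0.7L$, and no chord of length at most $3m$ has an end on $\CC_2$.
\item $X'$ is $m$-tame, and no arc of $X'$ of length at most $m$ with both ends in $Y\cup\alpha$ crosses the curves.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{close}, $i_2$ is uniform up to a factor $1+O(1/n)$. So at any given time, $\CC_2$ is at any given vertex with probability $O(1/n)$. The $0.7L$-neighborhood of $Y\cup\alpha$ contains at most $n^{0.7+o(1)}$ vertices, which gives the first part of (b).

By Lemma \ref{chord}(a), except with negligible probability, $u_2$ is $3Km$-thick and more than $3Km$ from $u_1$. Lemma \ref{chord}(b) with $r=3m$ gives the rest of (b). With $r=r_1$ it shows that the curves are simple and disjoint.

The curve $\CC_1$ cannot reach $Y$ at times $|k|\leq cr_3$. By \eqref{spread}, it reaches $Y$ later with probability at most $CTe^{4r_2}\rho^{cr_3}$. Similarly, it meets $\alpha$ at a time $|k|\geq r_1$ with probability at most $CTL\rho^{r_1}$. Both bounds are negligible. By \eqref{escape}, any earlier meeting involves only the parts of $\CC_1$ and $\alpha$ within parameter distance $Cr_1$ of the base point. These lie in an embedded ball, because $u_1$ is $r_2$-thick, so they meet only over $z'$. This proves (a).

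Finally, (c) follows from (b) and Lemma \ref{nonew}, since an arc that crosses the curves has a piece ending on $\CC_2$.
\end{proof}

\section{Distances in a random cover}\label{sec:dist}

\subsection{Sparse covers}
For $x,x'\in X$, let $U(x,x')$ be the union of all arcs from $x$ to $x'$ of length at most $0.8L$.

\begin{definition}
$X$ is \emph{sparse} if every $U(x,x')$ is covered by $e^{2r_3}$ unit balls.
\end{definition}

A tame sparse cover has few arcs up to $0.8L$. Indeed, for $m\leq r_6/4$ use \eqref{cyclic}. For larger $m$, cut an arc of length at most $m$ into $O(m/r_6)$ parts of length at most $r_6/10$, and move each cut point to the center of a covering ball. By \eqref{cyclic}, there are at most $(Cr_6e^{2r_3})^{Cm/r_6}\leq e^{m/\log L}$ resulting homotopy classes.

\begin{proposition}\label{sparse}
The probability that $X_n$ is tame but not sparse is $O(n^{-12})$.
\end{proposition}

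\begin{proof}
Let $Y$ be a set of vertices. An \emph{ear} of $Y$ is an arc of length at most $0.9L$, with both ends in $Y$, whose midpoint $u_1$ satisfies \eqref{escape} and $d(u_1,Y)\geq r_3$. To \emph{add} the ear is to enlarge $Y$ by all vertices within $\Delta$ of it.

\emph{Step 1: finding an ear.} Suppose an arc $\beta$ of length at most $0.8L+2\Delta$, with ends in $Y$, attains its maximal distance $H$ from $Y$ at time $t$. We claim that $Y$ has an ear if $H\geq r_3+C$.

Lift $\beta$ to $\HH$, and let $y_\pm$ be lifts of points of $Y$ nearest to $\beta(t\pm1)$. Then
\[
d(y_\pm,\beta(t\pm1))\leq H\leq d(y_\pm,\beta(t))\leq H+1.
\]
So $y_+$ and $y_-$ lie beyond the perpendiculars to $\beta$ at $t+\frac12$ and $t-\frac12$ respectively. Hence $[y_-,y_+]$ has length $2H+O(1)\leq0.9L$, and its midpoint is within $O(1)$ of $\beta(t)$. In $X$, the midpoint is at distance at least $H-O(1)$ from $Y$. The point at parameter distance $s$ from the midpoint is within $H-s+O(1)$ of $Y$. This gives \eqref{escape} with an absolute constant $C_0$, and proves the claim.

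Given two vertices, let $Y_0$ consist of them and of all vertices within $\Delta$ of a closed geodesic of length at most $r_2$. Add ears successively to get $Y_1,Y_2,\dots$. In an $r_2$-tame cover, $\#Y_l\leq e^{3r_2}$ for $l\leq200$.

Suppose the process stops before step $200$. Then all arcs of length at most $0.8L+2\Delta$ between the two vertices lie within $r_3+C$ of the last set $Y_l$. By convexity, $U(x,x')$ is then covered by $e^{2r_3}$ unit balls whenever $x,x'$ are within $\Delta$ of these vertices. So in a tame cover that is not sparse, $200$ ears can be added for some two initial vertices.

\emph{Step 2: the cost of an ear.} Encode the $l$-th ear by its element $\gamma_l\in\Gamma$ and by the positions of its ends in $Y_{l-1}$, listed by increasing label. There are at most $n^{0.9+o(1)}$ codes for each ear. Fix the initial vertices and all $200$ codes.

Put $m_l=(12K^2)^{l-200}r_6$. Let $E_l$ be the event that $X_n$ is $m_l$-tame and that the first $l$ codes describe successive ears. We claim that
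\begin{equation}\label{ear}
\PP(E_l)\leq\frac2n\PP(E_{l-1})+n^{-\infty}.
\end{equation}

Fix the labels of the two coded ends of the $l$-th ear. For mixing $X\in E_l$, apply Lemma \ref{remove} at the midpoint of this ear, with $m=m_{l-1}$ and with $Y$ the $2\Delta$-neighborhood of $Y_{l-1}$. There are few arcs up to $m_l/4=3K^2m$. The midpoint is $r_2$-thick because it is far from $Y_0$.

The set $Y$ contains the $\Delta$-neighborhoods of the earlier ears and of the closed geodesics of length at most $r_2$. The switch misses $Y$, and creates no such closed geodesic by Lemma \ref{nonew}. So $Y_0,\dots,Y_{l-1}$ are unchanged. By Lemma \ref{remove}(c), the distance conditions on the earlier ears persist. Thus $X'\in E_{l-1}$, with the same labels at the coded ends. Lemma \ref{switch}(a), summed over these labels, gives \eqref{ear}.

The probability in the proposition is therefore at most
\[
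n^2\big(n^{0.9+o(1)}\cdot2/n\big)^{200}+n^{-\infty}=O(n^{-12}).\qedhere
\]
\end{proof}

Sparseness prevents the random curves from offering shortcuts.

\begin{lemma}\label{feet}
Let $X$ be mixing and sparse, and let $x'\in X$. Except with negligible probability, the following holds for $e=1,2$. Every arc from $x'$ to $\CC_e$ of length $H\leq0.7L$ is homotopic to an arc from $x'$ to $u_e$ of length at most $H+Cr_4$, followed by the segment $[z,z']$ and by a path of length at most $L$ along $\CC_e$.
\end{lemma}

\begin{proof}
Lift the arc so that it runs from a lift $\tilde x$ of $x'$ to $A_w$. It suffices to show that the foot of the perpendicular from $\tilde x$ occurs at a time $|k|\leq r_4$.

Suppose it occurs at a time $r_4<k\leq T/2$; negative times are symmetric. The segment from $z_{k-r_4}$ to $\tilde x$ has length at most $0.8L$ and passes within $C$ of $z_k$. Hence $[z_k,i_e]$ lies within $C$ of $U([z_{k-r_4},i_e],x')$, a set determined at time $k-r_4$. By \eqref{spread}, this happens for some $k$ with probability at most $CTe^{2r_3}\rho^{r_4}$, which is negligible.
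\end{proof}

\subsection{Proof of Theorem \ref{two}(ii)}
List $\A(x,y)$ by nondecreasing length. Let $G_k$ be the probability that $\G$ holds and none of the first $k$ elements joins $x$ to $y$. Let $\gamma$ be the $k$-th element, and suppose its length is $s>L-r_1$. Define
\begin{align*}
\U&=\{X\in\G\text{ sparse}:\gamma\text{ is the first element joining $x$ to $y$}\},\\
\V&=\{X\in\G:\text{none of the first $k$ elements joins $x$ to $y$}\}.
\end{align*}
We claim that, with $\eta$ negligible,
\begin{equation}\label{down}
\PP(\U)\leq(1+\eta)G_k/n+n^{-\infty}.
\end{equation}

Split both sets according to whether $v=[\alpha(s/2-D-1),i]$ is $2r_2$-thick. We apply Lemma \ref{switch}(a) to each part. For $X\in\U$ the arc $\alpha$ is minimizing, so \eqref{escape} holds at all of its points.

If $v$ is $2r_2$-thick, take $t=s/2$ and let $Y$ be the union of the $\Delta$-balls about $x$ and $y$. Then $u_1$ is $r_2$-thick.

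If $v$ is not $2r_2$-thick, take $t=s/2+r_3$ and add to $Y$ the $2r_2$-ball about $v$. Again $u_1$ is $r_2$-thick. Otherwise, by tangle-freeness, $v$ and $u_1$ would both lie within $2r_2$ of one closed geodesic of length at most $2r_2$. That would give $d(v,u_1)\leq Cr_2$, contradicting minimality.

In both cases Lemma \ref{remove} applies with $m=r_6$. Except with negligible probability, the choice is clean, $X'$ is tame, and the thickness status of $v$ is unchanged. Moreover, Lemma \ref{feet} and minimality give
\[
d(x,\CC_1)\geq t-Cr_4,\qquad d(y,\CC_1)\geq s-t-Cr_4.
\]
Since $\CC_2$ is more than $0.7L$ from $x$ and $y$, the local data are unchanged too.

Consider an arc from $x$ to $y$ in $X'$ that crosses the curves. If its first or last piece ends on $\CC_2$, its length is at least $0.7L+s/2-Cr_4>s$. Otherwise it contains a chord ending on $\CC_2$, and its length is at least $s-Cr_4+3r_6>s$. So no earlier element of the list joins $x$ to $y$ in $X'$. Hence $X'\in\V$, and \eqref{down} follows.

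By Proposition \ref{sparse}, we get $G_{k-1}\leq(1+(1+\eta)/n)G_k+e_k$ with $e_k\geq0$ and $\sum_ke_k=O(n^{-10})$. Iterate over the elements of length more than $L-r_1$. Since $\eta\lambda(x,y)\to0$, this proves (ii). \qed

\subsection{Typical elements}
Let $\gamma\in\A(x,y)$ have length $s>L-r_1$, and take $z=\alpha(s/2)$.

\begin{definition}
The element $\gamma$ is \emph{typical} in $X$ if the following two conditions hold, together with their analogues for $\gamma^{-1}$ and the pair $(y,x)$.
\begin{enumerate}[label=(T\arabic*)]
\item If a lift of a marked point to the sheet $i$ is within $0.7L$ of $[p,z]$, then its nearest point on $[p,z]$ is within $r_4+1$ of $p$.
\item No nontrivial element of $\Gamma$ moves both $p$ and $z$ by at most $2\sqrt L$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{typical}
In a tame sparse cover, the number of elements that are not typical is at most $\eta n$, with $\eta$ negligible.
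\end{lemma}

\begin{proof}
By an area comparison, an interval of directions at $p$ of length $\theta\geq e^{-0.6L}$ contains the directions of at most $C\theta e^R$ points $\gamma q$ within distance $R$. Recall that $e^R\leq nL^2$.

Suppose (T1) fails for a marked point $x'$, with nearest point at a time in $[k,k+1)$. Here $r_4\leq k\leq0.6L$. Divide the directions at $p$ into $O(e^{k-r_4})$ intervals, on each of which $\alpha(k-r_4)$ stays within $C$ of a fixed point $p'$. The segment from $p'$ to the offending lift has length at most $0.8L$ and passes within $C$ of $\alpha(k)$. So $\alpha(k)$ projects to within $C$ of $U([p',i],x')$.

By sparseness and \eqref{cyclic}, $\alpha(k)$ is therefore within $C$ of one of $O(r_4e^{2r_3})$ points of $\HH$, determined by $p'$. Each of these accounts for an interval of directions of length $Ce^{-k}$. Summing over the intervals and over $k$, at most $CLr_4e^{2r_3-r_4}e^R$ elements fail (T1).

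For (T2), there are $e^{O(\sqrt L)}$ nontrivial elements moving $p$ by at most $2\sqrt L$. If one of them also moves $z$ by at most $2\sqrt L$, then $[p,z]$ stays within $O(\sqrt L)$ of its axis. This confines the direction of $\alpha$ to two intervals of length $e^{-0.4L}$. The conditions for $\gamma^{-1}$ are symmetric.
\end{proof}

\subsection{Proof of Theorem \ref{two}(i)}
Form the disjoint union of the sets $\A(x,y)$ over the pairs, and list it by nondecreasing length. Divide the elements of length more than $L-r_1$ into $O(L^8)$ consecutive blocks. Do this so that each block has at most $n/L^5$ elements, with lengths differing by at most $1$.

Fix a block $B$ and an element $\gamma\in B$, of length $s$, belonging to the pair $(x,y)$. Let $\V$ be the set of $X\in\G$ in which no element up to the end of $B$ joins its pair. Let $\U_\gamma$ be the set of $X\in\G$ in which $\gamma$ is the only such element that does.

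\emph{Claim.} Suppose $X\in\V$ is mixing and sparse, and $\gamma$ is typical in $X$. Then, except with negligible probability, a random choice is clean and gives $X'\in\U_\gamma$.

\begin{proof}[Proof of the claim]
Note that $d(x,y)\geq s-1$. Consider an arc from a marked point $x'$ to $u_1$ of length $s/2+m$, where $m\leq L/10$. Its lift ending at $z$ starts at some distance $H$ from $[p,z]$, and (T1) gives
\[
s/2+m\geq H+s/2-r_4-C.
\]
We conclude the following.
\begin{itemize}
\item[$(*)$] We have $m\geq-r_4-C$, and the arc is homotopic to an arc from $x'$ to $x$ of length at most $m+2r_4+C$, followed by $[p,z]$.
\end{itemize}
The same holds for $u_2$, with $y$ and the other half of $\alpha$.

By $(*)$, an element of $\Gamma$ giving a loop of length at most $\sqrt L$ at $u_1$ would move $p$ by at most $2\sqrt L$, contrary to (T2). So $u_1$ is $\sqrt L$-thick, and likewise $u_2$. Also $d(u_1,u_2)>\sqrt L$, since otherwise $(*)$ with $x'=y$ would give $d(x,y)\leq2\sqrt L$. By Lemmas \ref{chord} and \ref{feet}, we may therefore assume that there is no chord of length at most $3r_6$, and that the conclusion of Lemma \ref{feet} holds for every marked point.

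Together with $(*)$, this shows that all marked points are at distance at least $s/2-Cr_4$ from the curves. An extra intersection of $\alpha^\pm$ with the curves would then give a chord of length at most $Cr_4$. So the choice is clean. The local data are unchanged, and $X'$ is tame by Lemma \ref{nonew}. Hence $X'\in\G$, and $\gamma$ joins $x$ to $y$ in $X'$.

Let $\beta$ be any element, up to the end of $B$, that joins its pair in $X'$. Its arc has length at most $s+1$, and it crosses the curves because $X\in\V$. The first and last pieces have length at least $s/2-Cr_4$, and any other piece would be longer than $3r_6$. So there is exactly one crossing, and both pieces have length at most $s/2+Cr_4$.

Apply Lemma \ref{feet} and $(*)$ to the two pieces. The piece ending on $\CC_1$ is homotopic to an arc of length at most $r_5$ from its marked end to $x$, followed by $\alpha^-$ and a path along $\CC_1$. The other piece has the same description with $y$, $\alpha^+$ and $\CC_2$.

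By the assumption on two pairs, $\beta$ must belong to $(x,y)$. Since $d(x,y)>r_5$, the piece starting at $x$ is the one that ends on $\CC_1$. The two paths along the curves have length at most $L$ and join the same points of $A_w/\langle w\rangle$, a circle of length at least $cL^2$. So they cancel after projection to $S$. Therefore $\beta\in\Lambda_x\gamma\Lambda_y$, which means that $\beta=\gamma$.
\end{proof}

Let $G_B=\PP(\V)$, and let $G_B^-$ be the corresponding probability for the elements preceding $B$. The sets $\U_\gamma$ are disjoint, and their total probability is at most $G_B^--G_B$. Apply Lemma \ref{switch}(b) to $\U_\gamma$ and to the sparse members of $\V$ in which $\gamma$ is typical, and sum over $\gamma\in B$. By Lemma \ref{typical} and Proposition \ref{sparse},
\[
G_B^--G_B\geq\Big(\frac{\#B}n-\eta\Big)G_B-O(n^{-12}),
\]
with $\eta$ negligible. We have $\sum_B\#B/n=\lambda-O(e^{-r_1})$ and $\sum_B(\#B/n)^2=O(L^{-3})$. Iterating over the $O(L^8)$ blocks, we obtain
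\[
\PP\big(\G,\ d(x,y)>R\text{ for each pair}\big)\leq(1+o(1))e^{-\lambda}\PP(\G)+O(n^{-10}).
\]
This completes the proof of Theorem \ref{two}. \qed

\begin{thebibliography}{99}
\bibitem{Bav} C. Bavard, Disques extr\'emaux et surfaces modulaires, Ann. Fac. Sci. Toulouse Math. (6) {\bf 5} (1996), 191--202.

\bibitem{BF} B. Bollob\'as and W. Fernandez de la Vega, The diameter of random regular graphs, Combinatorica {\bf 2} (1982), 125--134.

\bibitem{BC} C. Bordenave and B. Collins, Eigenvalues of random lifts and polynomials of random permutation matrices, Ann. of Math. (2) {\bf 190} (2019), 811--875.

\bibitem{BS} A. Broder and E. Shamir, On the second eigenvalue of random regular graphs, Proc. 28th FOCS (1987), 286--294.

\bibitem{BCP} T. Budzinski, N. Curien and B. Petri, On the minimal diameter of closed hyperbolic surfaces, Duke Math. J. {\bf 170} (2021), 365--377.

\bibitem{CL} Y. Cai and Q. Luo, On the minimal diameter of finite covers, arXiv:2608.12887.

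\bibitem{CGTV} C.-F. Chen, J. Garza-Vargas, J. Tropp and R. van Handel, A new approach to strong convergence, arXiv:2405.16026.

\bibitem{FJRST} J. Friedman, A. Joux, Y. Roichman, J. Stern and J.-P. Tillich, The action of a few permutations on $r$-tuples is quickly transitive, Random Structures Algorithms {\bf 12} (1998), 335--350.

\bibitem{Good} A. Good, {\it Local analysis of Selberg's trace formula}, Lecture Notes in Math. 1040, Springer, 1983.

\bibitem{KT} E. Kim and Z. Tao, Polynomial bounds for eigenfunctions and eigenvalues on random covers of hyperbolic surfaces, arXiv:2603.01127.

\bibitem{LiS} M. Liebeck and A. Shalev, Fuchsian groups, coverings of Riemann surfaces, subgroup growth, random quotients and random walks, J. Algebra {\bf 276} (2004), 552--601.

\bibitem{LyS} R. Lyndon and M.-P. Sch\"utzenberger, The equation $a^M=b^Nc^P$ in a free group, Michigan Math. J. {\bf 9} (1962), 289--298.

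\bibitem{MNP} M. Magee, F. Naud and D. Puder, A random cover of a compact hyperbolic surface has relative spectral gap $\frac3{16}-\varepsilon$, Geom. Funct. Anal. {\bf 32} (2022), 595--661.

\bibitem{MP} M. Magee and D. Puder, The asymptotic statistics of random covering surfaces, Forum Math. Pi {\bf 11} (2023), e15.

\bibitem{MPvH} M. Magee, D. Puder and R. van Handel, Strong convergence of uniformly random permutation representations of surface groups, arXiv:2504.08988.

\bibitem{Maoz} Y. Maoz, Asymptotic independence for random permutations from surface groups, arXiv:2310.18637.

\bibitem{Mar} G. Margulis, {\it On some aspects of the theory of Anosov systems}, Springer, 2004.

\bibitem{MaP} J. Mathien and B. Petri, A sharper bound on the minimal possible diameter of a closed hyperbolic surface, arXiv:2605.02686.

\bibitem{Mau} B. Maurey, Construction de suites sym\'etriques, C. R. Acad. Sci. Paris S\'er. A-B {\bf 288} (1979), A679--A681.

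\bibitem{McK} B. McKay, Subgraphs of random graphs with specified degrees, Congr. Numer. {\bf 33} (1981), 213--223.

\bibitem{MT} L. Monk and J. Thomas, The tangle-free hypothesis on random hyperbolic surfaces, arXiv:2008.09363.
\end{thebibliography}

\end{document}
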